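\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,dsfont}
\usepackage[shortlabels]{enumitem}
\usepackage[english]{babel}
\usepackage{hyperref}

\calclayout
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\mass}{\mathfrak m}
\newcommand{\sN}{\mathsf N}
\newcommand{\one}{\mathds 1}
\renewcommand{\L}{\operatorname{L}}
\newcommand{\Cont}{\operatorname{C}}
\DeclareMathOperator{\supp}{supp}
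\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\allowdisplaybreaks

\title[Harnack's inequality for the kinetic $p$-Laplace equation]
{Harnack's Inequality and the Barenblatt Solution for the Kinetic $p$-Laplace Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that nonnegative solutions to the kinetic $p$-Laplace equation obey an
  intrinsic Harnack inequality if and only if $2-\frac{2}{2d+1}<p<2+\frac1d$.
  In this range the inequality, and with it H\"older continuity, persists under
  small measurable perturbations of the diffusion. The proof rests on a
  self-similar fundamental solution, which we construct. For $p>2$ we also show
  that this solution is unique and attracts all nonnegative solutions of the same mass.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns pointwise bounds for nonnegative solutions $f=f(t,x,v)$, where
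$t\in\R$ and $x,v\in\R^d$, to the kinetic $p$-Laplace equation
\begin{equation}\label{eq:model}
  (\partial_t+v\cdot\nabla_x)f-\nabla_v\cdot(|\nabla_vf|^{p-2}\nabla_vf)=0,
  \qquad 1<p<\infty,
\end{equation}
and to its perturbations
\begin{equation}\label{eq:general}
  (\partial_t+v\cdot\nabla_x)f-\nabla_v\cdot A(t,x,v,f,\nabla_vf)=0.
\end{equation}
Here $A$ is a Carath\'eodory vector field such that, for some $\delta\in[0,\frac12]$,
\begin{equation}\label{eq:close}
  \bigl|A(t,x,v,\eta,\xi)-|\xi|^{p-2}\xi\bigr|\le\delta|\xi|^{p-1}.
\end{equation}
No continuity in $(t,x,v)$ and no monotonicity in $\xi$ is required. By a solution we
mean a locally bounded weak solution; see Definition~\ref{def:solution}.

\medskip

For $p=2$ and rough coefficients, local boundedness goes back to Pascucci and
Polidoro \cite{PP}, and the Harnack inequality to Golse, Imbert, Mouhot and Vasseur
\cite{GIMV}. Garain and Nystr\"om carried this theory over to nonlinear fluxes of
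linear growth and listed the passage to $p$-growth among their open problems
\cite[Section~6]{GN}. Dietert, Niebel and Zacher \cite{DNZ} took the first step for
$p\ne2$. They proved local boundedness for $2-\frac2{3d+2}<p<2+\frac2d$ and asked for
a H\"older estimate. Niebel \cite{N} obtained the underlying gain of integrability for
nonlocal diffusion. These works contain no lower bounds for solutions when $p\neq2$.

For solutions independent of $x$, the Harnack inequality holds in cylinders whose
shape depends on the size of the solution, and it does so exactly for
$p>\frac{2d}{d+1}$; see DiBenedetto \cite{DB}, DiBenedetto and Kwong \cite{DK}, and
the monograph \cite{DGV}. We show that the transport term moves this threshold and
creates a second one in the degenerate regime. The correct range is
\begin{equation}\label{eq:range}
  2-\frac{2}{2d+1}<p<2+\frac1d .
\end{equation}

\medskip

To state the result, we use the Galilean group law and the intrinsic dilations
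\begin{align*}
  (t_0,x_0,v_0)\circ(t,x,v) & =(t_0+t,\ x_0+x+tv_0,\ v_0+v),                    \\
  D_{\kappa,r}(t,x,v)       & =(\kappa^{2-p}r^pt,\ \kappa^{2-p}r^{p+1}x,\ rv),
\end{align*}
in which $\kappa>0$ is a level and $r>0$ a radius. Put
\[
  Q=(-1,1)\times B_1\times B_1,\quad
  Q^+=(1,2)\times B_1\times B_1,\quad
  Q^-=(-2,-1)\times B_1\times B_1,
\]
and $LQ=(-L,L)\times B_L\times B_L$. We write
$Q_{\kappa,r}(z_0)=z_0\circ D_{\kappa,r}Q$ and
$Q^\pm_{\kappa,r}(z_0)=z_0\circ D_{\kappa,r}Q^\pm$.

\begin{theorem}\label{thm:harnack}
  Let $p$ satisfy \eqref{eq:range}. There are constants $\delta,c\in(0,\frac12]$ and
  $C,L\ge2$, depending only on $d$ and $p$, with the following property. If $A$
  satisfies \eqref{eq:close}, then every solution $f$ to \eqref{eq:general} in an open
  set $\Omega$ is locally H\"older continuous. If moreover $f\ge0$ and $f(z_0)>0$, then
  \begin{align}
    f(z_0)                      & \le C\inf_{Q^+_{\kappa,r}(z_0)}f
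                                & & \text{for }\kappa=c\,f(z_0),\label{eq:forward}   \\
    \sup_{Q^-_{\kappa,r}(z_0)}f & \le Cf(z_0)
                                & & \text{for }\kappa=c^{-1}f(z_0),\label{eq:backward}
  \end{align}
  in each case for all $r>0$ such that $z_0\circ D_{\kappa,r}(LQ)\subset\Omega$.
\end{theorem}

The range cannot be enlarged, not even by its endpoints.

\begin{theorem}\label{thm:sharp}
  Let $1<p\le2-\frac2{2d+1}$ or $p\ge2+\frac1d$. Then there are no constants
  $c,C,L>0$ for which \eqref{eq:forward} holds for all bounded, continuous,
  nonnegative solutions to \eqref{eq:model}.
\end{theorem}

Positivity will be propagated by comparison with a nonlinear counterpart of
Kolmogorov's fundamental solution. Its exponents are
\begin{equation}\label{eq:ab}
  a=\frac{d(p+2)}{\sN},\qquad b=\frac{1-d(p-2)}{\sN},
  \qquad\text{where }\sN=p+2d(p-2).
\end{equation}
We call $f$ a \emph{finite-mass solution} if, for every $s>0$, the function $f(s)$ is
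nonnegative, bounded and integrable on $\R^{2d}$, and $f$ is the energy solution to
\eqref{eq:model} on $[s,\infty)$ with this datum; see Section~\ref{sec:cauchy}.

\begin{theorem}\label{thm:barenblatt}
  Let $p$ satisfy \eqref{eq:range}. For every $M>0$ there is a finite-mass solution
  \[
    \cB_M(t,x,v)=t^{-a}F_M\bigl(t^{-1-b}x,\ t^{-b}v\bigr)
  \]
  whose profile $F_M$ is continuous, has integral $M$, and satisfies $F_M(0,0)>0$.
  If $p>2$, then $F_M$ has compact support. If $p<2$, then
  $0<F_M\le C_M(1+|x|+|v|)^{-p/(2-p)}$.
\end{theorem}

In the degenerate regime we obtain, in addition, the kinetic version of the theorem
of Kamin and V\'azquez \cite{KV}.

\begin{theorem}\label{thm:asymptotics}
  Let $2<p<2+\frac1d$ and let $f$ be a finite-mass solution of mass $M>0$. Then
  \[
    \norm{f(t)-\cB_M(t)}_{\L^1}+t^a\norm{f(t)-\cB_M(t)}_{\L^\infty}\to0
    \qquad\text{as }t\to\infty .
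  \]
  If $f(t)$ converges narrowly, as $t\to0$, to $M$ times the Dirac mass at the origin,
  then $f=\cB_M$.
\end{theorem}

\begin{remark}[The two thresholds]
  Condition \eqref{eq:range} says that $a$ and $b$ are finite and positive. Thus a
  concentrated mass decays in height while it spreads in velocity. The lower threshold
  is the critical exponent of the parabolic $p$-Laplacian in dimension $2d$. Above the
  upper threshold, a fixed mass spread over a given range of velocities is diluted by
  free transport faster than by diffusion. For $2+\frac1d\le p<2+\frac2d$, weak
  solutions are therefore locally bounded by \cite{DNZ}, yet the Harnack inequality fails.
\end{remark}

\begin{remark}[On the assumptions]
  By \cite[Theorem~1.1]{DNZ}, local boundedness of weak solutions is automatic in the
  part $p>2-\frac2{3d+2}$ of \eqref{eq:range}. The constants in \eqref{eq:forward} and
  \eqref{eq:backward} never depend on a bound for $f$. A constant factor in front of
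  the diffusion is removed by dilating $(t,x)$. Hence Theorem~\ref{thm:harnack} applies
  locally to $A=\mathfrak a(t,x,v)|\xi|^{p-2}\xi$ for every continuous $\mathfrak a>0$.
\end{remark}

The outline of our proof is that of DiBenedetto \cite{DB}: find a small cylinder on
which $f$ is large, and place a Barenblatt solution underneath. For kinetic equations
of porous medium type, Brigati, Carlier and Dolbeault \cite{BCD} found such a solution
in closed form; see also \cite{BDM,HWZ}. We know of no formula for \eqref{eq:model}.
The closest work in method is that of Ciani, Mosconi and Vespri \cite{CMV} on
anisotropic slow diffusion. From there we take the plan of constructing the profile
abstractly and proving its positivity at the origin by comparison with its own
translates, as well as the use of a Krylov--Safonov selection of points and of local
clustering in the sense of \cite{DGVc}.

Several steps need different arguments here. The profile is obtained as an upper limit
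of rescaled solutions. This requires no compactness and covers $p<2$ as well.
Positivity is steered to the origin in two moves, one in position and one in velocity,
whose order depends on the sign of $p-2$. The comparison is made in an integral sense,
so that it tolerates both the tails of the profile and the error in \eqref{eq:close}.
Finally, uniqueness is proved without a strong maximum principle: a logarithmic estimate
shows that the order of two limit solutions persists along free characteristics, and in
self-similar variables all of these run into the origin.

Section~\ref{sec:weak} sets up weak solutions and the Cauchy problem, and
Section~\ref{sec:dg} contains two estimates of De~Giorgi type. The Barenblatt solution
is constructed in Section~\ref{sec:barenblatt} and used to expand positivity in
Section~\ref{sec:expansion}. Theorems~\ref{thm:harnack} and~\ref{thm:barenblatt} are
completed in Section~\ref{sec:harnack}. Sections~\ref{sec:sharp} and~\ref{sec:unique}
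prove Theorems~\ref{thm:sharp} and~\ref{thm:asymptotics}.

We make no claim about measurable coefficients of large oscillation, and we do not know
whether Theorem~\ref{thm:asymptotics} extends to $p<2$.

\subsection*{Notation}
We write $z=(t,x,v)$, $Y=\partial_t+v\cdot\nabla_x$, $A_p(\xi)=|\xi|^{p-2}\xi$ and
$p'=p/(p-1)$. For $p<2$ we set $\gamma=p/(2-p)$, so that $\sN>0$ means $\gamma>2d$.
The mass of $f$ at time $t$ is $\int f(t)\dx(x,v)$, and $X$ is the set of nonnegative
functions in $\L^1\cap\L^\infty(\R^{2d})$. We use the envelopes
$f^*(z)=\lim_{\varepsilon\to0}\esssup_{|z'-z|<\varepsilon}f(z')$ and $f_*=-(-f)^*$.
On an open set, $\sup f^*=\esssup f$. All constants may depend on $d$ and $p$.

\section{Weak solutions and intrinsic scaling}\label{sec:weak}

In this section and the next, $p\in(1,\infty)$ is arbitrary unless stated otherwise.

\subsection{Weak solutions}

Only the following consequence of \eqref{eq:general} and \eqref{eq:close} will be used.

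\begin{definition}\label{def:solution}
  Let $\Omega\subset\R^{1+2d}$ be open and $\delta\in[0,\frac12]$. A function
  $f\in\L^\infty_{\mathrm{loc}}(\Omega)$ with $\nabla_vf\in\L^p_{\mathrm{loc}}(\Omega)$
  is a \emph{$\delta$-solution} if $Yf=\nabla_v\cdot S$ in distributions for a
  measurable field $S$ with
  \[
    |S-A_p(\nabla_vf)|\le\delta|\nabla_vf|^{p-1}.
  \]
  It is a \emph{solution} to \eqref{eq:general} if $S=A(t,x,v,f,\nabla_vf)$.
\end{definition}

In particular, $S\cdot\nabla_vf\ge\frac12|\nabla_vf|^p$ and
$|S|\le2|\nabla_vf|^{p-1}$. If $f$ is a $\delta$-solution, then so are $k\pm f$ for
$k\in\R$, and
\begin{equation}\label{eq:scaling}
  z\mapsto\kappa^{-1}f(z_0\circ D_{\kappa,r}z).
\end{equation}
We have $D_{\kappa,r}D_{\kappa',r'}=D_{\kappa\kappa',rr'}$. The transformation
\eqref{eq:scaling} divides the mass by
\begin{equation}\label{eq:mass-factor}
  \mass(\kappa,r):=\kappa^{1-d(p-2)}r^{d(p+2)}=\kappa\,\tau^dr^{2d},
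  \qquad\text{where }\tau=\kappa^{2-p}r^p .
\end{equation}

\subsection{The chain rule}

\begin{lemma}\label{lem:chain}
  Suppose that $Yu=\nabla_v\cdot S$ in $\Omega$.
  \begin{enumerate}[(i)]
    \item Let $u\in\L^\infty_{\mathrm{loc}}$, $\nabla_vu\in\L^p_{\mathrm{loc}}$ and
          $S\in\L^{p'}_{\mathrm{loc}}$. For $\eta\in\Cont^2(\R)$, and for $\eta(s)=s_+^2$,
          \[
            Y\eta(u)=\nabla_v\cdot(\eta'(u)S)-\eta''(u)\,S\cdot\nabla_vu .
          \]
          If $S\cdot\nabla_vu\ge0$, then $Yu_+\le\nabla_v\cdot(\one_{\{u>0\}}S)$.
    \item Let $\Omega=I\times\R^{2d}$ with a bounded interval $I$, and let
          $u\in\L^\infty(I;\L^2)$, $\nabla_vu\in\L^p(\Omega)$, $S\in\L^{p'}(\Omega)$.
          Then $u\in\Cont(\bar I;\L^2)$. If $\eta\in\Cont^2(\R)$, $\eta(0)=\eta'(0)=0$
          and $\eta''$ is bounded, then
          \[
            \int\eta(u(t_2))-\int\eta(u(t_1))
            =-\int_{t_1}^{t_2}\!\!\int\eta''(u)\,S\cdot\nabla_vu .
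          \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  In the coordinates $(t,y,v)$ with $y=x-tv$, the fields $Y$ and $\nabla_v$ become
  $\partial_t$ and $\nabla_v-t\nabla_y$. Both commute with mollification in $(y,v)$.
  The mollified function $u_\varepsilon$ is smooth in $(y,v)$ and absolutely continuous
  in $t$, so the identity in (i) holds for $u_\varepsilon,S_\varepsilon$ and passes to the
  limit. The statements on $s_+^2$ and $s_+$ follow by approximation with convex
  functions vanishing on $(-\infty,0]$.

  In (ii), $u_\varepsilon$ is bounded, weakly continuous in $\L^2$, and tends to zero at
  infinity for each $t$. If $\eta$ vanishes near $0$, then $\eta'(u_\varepsilon)\in\L^p(\Omega)$
  has compact support for each $t$. Integration by parts then gives the identity for
  $u_\varepsilon$. Cutting off $\eta''$ near $0$ and using dominated convergence extends it
  to all admissible $\eta$. The choice $\eta(s)=s^2$ shows that
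  $u_\varepsilon\in\Cont(\bar I;\L^2)$. The same identity for
  $u_\varepsilon-u_{\varepsilon'}$, averaged in $t_1$, shows that $(u_\varepsilon)$ is
  Cauchy in this space. We let $\varepsilon\to0$.
\end{proof}

Testing (i) for $\eta(s)=s_+^2$ with $\chi^p$, where $0\le\chi\in\Cont_c^\infty(\Omega)$,
and using Young's inequality, we obtain for every $\delta$-solution $g$ the energy estimate
\begin{equation}\label{eq:caccioppoli}
  \int\chi^p|\nabla_vg_+|^p\lesssim\int\bigl(g_+^2\,|Y\chi^p|+g_+^p\,|\nabla_v\chi|^p\bigr).
\end{equation}

\subsection{The Cauchy problem}\label{sec:cauchy}

An \emph{energy solution} on $[s,\infty)$ is a distributional solution
$f\in\Cont([s,\infty);\L^2(\R^{2d}))$ to \eqref{eq:model} with
$\nabla_vf\in\L^p((s,\infty)\times\R^{2d})$.

\begin{lemma}\label{lem:cauchy}
  For $f_0\in\L^2(\R^{2d})$ there is exactly one energy solution $f(t)=P_tf_0$ with
  $f(0)=f_0$, and $2\norm{\nabla_vf}_{\L^p}^p\le\norm{f_0}_{\L^2}^2$. For two energy
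  solutions $f,g$ and $k\ge0$, the quantity $\int(f-g-k)_+\dx(x,v)$ does not increase in time.
\end{lemma}

Thus the semigroup $P_t$ preserves order, is a contraction in $\L^1$ and in $\L^\infty$,
and maps $X$ into itself.

\begin{proof}
  Apply Lemma~\ref{lem:chain}(ii) to $f-g$ and use the monotonicity of $A_p$. The choice
  $\eta(s)=s^2$ gives uniqueness. Convex functions $\eta\ge0$ increasing to $(s-k)_+$
  give the last assertion.

  Existence follows by the Galerkin method, as in \cite[Chapter~2]{Lions}. We work in the
  coordinates $(t,y,v)$ with an increasing sequence of finite-dimensional subspaces of
  $\Cont_c^\infty(\R^{2d})$ whose union is dense in $\L^2\cap\mathrm W^{1,p}$. The
  approximations satisfy
  \[
    \norm{f_n(T)}_{\L^2}^2+2\int_0^T\!\!\int|\nabla_vf_n|^p\le\norm{f_0}_{\L^2}^2 .
  \]
  Weak limits $f$ of $f_n$ and $S$ of $A_p(\nabla_vf_n)$ satisfy $Yf=\nabla_v\cdot S$,
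  $f(0)=f_0$ and $f_n(T)\rightharpoonup f(T)$. By Lemma~\ref{lem:chain}(ii),
  \[
    \limsup_{n\to\infty}\int_0^T\!\!\int A_p(\nabla_vf_n)\cdot\nabla_vf_n
    \le\tfrac12\norm{f_0}_{\L^2}^2-\tfrac12\norm{f(T)}_{\L^2}^2
    =\int_0^T\!\!\int S\cdot\nabla_vf .
  \]
  Hence $\int_0^T\!\int(S-A_p(\Xi))\cdot(\nabla_vf-\Xi)\ge0$ for all fields $\Xi\in\L^p$,
  and Minty's argument gives $S=A_p(\nabla_vf)$.
\end{proof}

One-dimensional parabolic solutions provide barriers in all directions of phase space.

\begin{lemma}\label{lem:barrier}
  Let $e\in\R^d$ be a unit vector and let $(\sigma,\ell)$ denote either of the pairs
  \[
    (t,\ e\cdot v)\qquad\text{and}\qquad\Bigl(\frac{t^{p+1}}{p+1},\ e\cdot(x-tv)\Bigr).
  \]
  Let $0\le t_0<t_1$ and $\Delta=\sigma(t_1)-\sigma(t_0)$. Let $f$ be an energy solution on
  $[t_0,\infty)$ with $0\le f\le K$ and $f(t_0)=0$ on $\{\ell>\ell_0\}$.
  \begin{enumerate}[(i)]
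    \item If $p>2$, then $f(t_1)=0$ on $\{\ell>\ell_0+C(K^{p-2}\Delta)^{1/p}\}$.
    \item If $p<2$, then $f(t_1)\le C\Delta^{1/(2-p)}(\ell-\ell_0)^{-\gamma}$ on
          $\{\ell>\ell_0\}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In both cases $Y\ell=0$, and $\nabla_v\ell$ depends only on $t$ and satisfies
  $|\nabla_v\ell|^p=\sigma'(t)$. So $h(\sigma,\ell)$ solves \eqref{eq:model} whenever
  $h_\sigma=(|h_\ell|^{p-2}h_\ell)_\ell$. Subtracting constants from $\sigma$ and $\ell$,
  we assume $\sigma(t_0)=\ell_0=0$. For $p>2$ we take the travelling wave
  \[
    h=c_p\lambda^{\frac1{p-2}}\bigl(\lambda(\Delta+\sigma)-\ell\bigr)_+^{\frac{p-1}{p-2}},
    \qquad c_p=\Bigl(\frac{p-2}{p-1}\Bigr)^{\frac{p-1}{p-2}},\qquad
    (\lambda\Delta)^p=(K/c_p)^{p-2}\Delta .
  \]
  For $p<2$ we take $\varepsilon>0$ and
  \[
    h=\bigl(2(p-1)\gamma^{p-1}(\sigma+\varepsilon)\bigr)^{\frac1{2-p}}\ell^{-\gamma}
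    \quad\text{for }\ell>0,\qquad h=\infty\quad\text{for }\ell\le0 .
  \]
  In either case $h\ge f$ at time $t_0$, and $\nabla_vh$ is bounded on
  $\{h\le K,\ t_0\le t\le t_1\}$. For $k>0$, the function $u=(f-h-k)_+$ vanishes outside
  $\{h<K\}\cap\{f>k\}$, whose time slices have bounded measure. By
  Lemma~\ref{lem:chain}(i), $Yu\le\nabla_v\cdot J$, where
  $J=\one_{\{u>0\}}(A_p(\nabla_vf)-A_p(\nabla_vh))$ is integrable on
  $(t_0,t_1)\times\R^{2d}$. Testing with cutoffs in $(x-tv,v)$ that increase to $1$ gives
  $\int u(t_1)\le\int u(t_0)=0$. Let $k,\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:mass}
  If $\sN>0$ and $p\ne2$, then $P_t$ preserves the mass of every $f_0\in X$.
\end{lemma}

\begin{proof}
  By contraction we may assume that $f_0$ has compact support. For $p>2$ the support stays
  bounded on bounded time intervals by Lemma~\ref{lem:barrier}, and the claim follows.

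  Let $p<2$, fix $T>0$, and allow constants to depend on $T$ and $f_0$. For large $R$,
  Lemma~\ref{lem:barrier} gives $f\lesssim R^{-\gamma}$ where $|(x-tv,v)|\ge R/2$ and
  $t\le T$. Set $E_R=\{0<t<T,\ R<|(x-tv,v)|<2R\}$. We repeat the proof of
  \eqref{eq:caccioppoli} on $(0,T)$ with an annular cutoff $\chi$ in $(x-tv,v)$. Since
  $Y\chi=0$ and $\chi f_0=0$, it gives
  $\int_{E_R}|\nabla_vf|^p\lesssim R^{2d-p-\gamma p}$. Now test \eqref{eq:model} with a
  cutoff in $(x-tv,v)$ that equals $1$ on the ball of radius $R$ and vanishes outside the
  ball of radius $2R$. The localised mass changes by at most
  \[
    \frac CR\int_{E_R}|\nabla_vf|^{p-1}\lesssim R^{2d-p-\gamma(p-1)}=R^{2d-\gamma},
  \]
  which tends to zero as $R\to\infty$.
\end{proof}

\section{De Giorgi's lemma and clustering}\label{sec:dg}

For bounded functions a gain of integrability starting from $\L^1$ is sufficient. As in
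\cite{PP}, we take it from Kolmogorov's fundamental solution of $Y-\Delta_v$,
\[
  \Gamma(t,x,v)=\Bigl(\frac{\sqrt3}{2\pi t^2}\Bigr)^d
  \exp\Bigl(-\frac{|v|^2}{4t}-\frac{3|x-tv/2|^2}{t^3}\Bigr)\one_{\{t>0\}} .
\]
Put $\Gamma'=(t\nabla_x+\nabla_v)\Gamma$. If $u,G_0,G_1$ are integrable with compact
support and $(Y-\Delta_v)u\le\nabla_v\cdot G_0+G_1$, then
\begin{equation}\label{eq:representation}
  u(z)\le\int\bigl(\Gamma'(\zeta^{-1}\circ z)\cdot G_0(\zeta)
  +\Gamma(\zeta^{-1}\circ z)\,G_1(\zeta)\bigr)\dx\zeta ,
\end{equation}
and equality in the hypothesis gives equality here. We have
$\norm{\Gamma'(t)}_{\L^q}^q\approx t^{-q/2-2d(q-1)}$, and a better bound holds for
$\Gamma$. So both kernels belong to $\L^q_{\mathrm{loc}}(\R^{1+2d})$ for $q=1+\frac1{4d+2}$.
For bounded $\Omega$, the right-hand side of \eqref{eq:representation} therefore defines a
bounded operator $\L^1(\Omega)\to\L^q(\Omega)$. As an operator
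$\L^1(\Omega)\to\L^1(\Omega)$ it is compact, because the kernels can be approximated in
$\L^1_{\mathrm{loc}}$ by smooth ones.

The constants in the next two lemmas do not depend on $\delta\in[0,\frac12]$.

\begin{lemma}\label{lem:dg}
  Let $\Omega'\Subset\Omega$ be bounded open sets and $K,k>0$. There is $\nu>0$ such that
  every $\delta$-solution $g$ in $\Omega$ with $g\le K$ and $|\{g>0\}|\le\nu$ satisfies
  $g\le k$ a.e.\ in $\Omega'$.
\end{lemma}

\begin{proof}
  Constants may depend on $\Omega,\Omega',K,k$. Choose open sets
  $\Omega=\Omega_0\Supset\Omega_1\Supset\dots\supset\Omega'$ and cutoffs
  $\chi_n\in\Cont_c^\infty(\Omega_n;[0,1])$ that equal $1$ on $\Omega_{n+1}$ and have first
  derivatives bounded by $C2^n$. Let
  \[
    k_n=(1-2^{-n})k,\qquad w=(g-k_n)_+,\qquad y_n=|\{g>k_n\}\cap\Omega_n| .
  \]
  By \eqref{eq:caccioppoli}, $\int\chi_n^p|\nabla_vw|^p\lesssim2^{np}y_n$. By
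  Lemma~\ref{lem:chain}(i), $u=\chi_n^pw$ satisfies \eqref{eq:representation} with
  \[
    G_0=\chi_n^p\one_{\{w>0\}}S-\nabla_vu,\qquad
    G_1=wY\chi_n^p-\one_{\{w>0\}}S\cdot\nabla_v\chi_n^p .
  \]
  Young's inequality gives $\norm{G_0}_{\L^1}+\norm{G_1}_{\L^1}\lesssim2^{np}y_n$, and hence
  $\norm u_{\L^q}\lesssim2^{np}y_n$. Since $u\ge2^{-n-1}k$ on
  $\{g>k_{n+1}\}\cap\Omega_{n+1}$, we find $y_{n+1}\lesssim2^{n(p+1)q}y_n^q$. As $q>1$,
  the sequence $y_n$ tends to zero if $y_0$ is small.
\end{proof}

\begin{definition}
  A function $f$ has a \emph{$(\kappa,r)$-bump} at $z$ if $f\ge\kappa$ a.e.\ in
  $Q_{\kappa,r}(z)$.
\end{definition}

If the function \eqref{eq:scaling} has a $(\kappa',r')$-bump at $z$, then $f$ has a
$(\kappa\kappa',rr')$-bump at $z_0\circ D_{\kappa,r}z$.

\begin{lemma}\label{lem:cluster}
  For every $K>1$ there is $\theta>0$ such that every $\delta$-solution $f$ in $Q$ with
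  $0\le f\le K$ and $f^*(0)>1$ has a $(\frac14,\theta)$-bump at some point of $Q$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:dg} for $f-\frac34$, the set $E=\{f>\frac34\}\cap\frac12Q$ has measure at
  least $\nu=\nu(K)>0$. Fix $\chi\in\Cont_c^\infty(Q)$ with $\chi=1$ on $\frac34Q$. Then
  $u=\chi f$ satisfies \eqref{eq:representation} with equality, where
  $G_0=\chi S-\nabla_vu$ and $G_1=fY\chi-S\cdot\nabla_v\chi$. By \eqref{eq:caccioppoli},
  their $\L^1$ norms are bounded in terms of $K$. So $u$ lies in a compact subset of $\L^1$
  that depends only on $K$. Right translations are strongly continuous isometries of
  $\L^1$. Hence there is $\omega(r)$, depending only on $K$ and tending to zero with $r$,
  such that for small $r$
  \[
    \int_{\frac12Q}\fint_{D_{1,r}Q}|f(z\circ\zeta)-f(z)|\dx\zeta\dx z\le\omega(r).
  \]
  For some $z\in E$ the inner average is at most $\omega(r)/\nu$. The $\delta$-solution
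  $g=\frac12-f(z\circ D_{1,r}\,\cdot)$ is then at most $\frac12$, and
  $|\{g>0\}\cap Q|\le4|Q|\omega(r)/\nu$. For small $r=r(K)$, Lemma~\ref{lem:dg} gives
  $f\ge\frac14$ a.e.\ in $z\circ D_{1,r}(\frac12Q)$. This set contains $Q_{1/4,\theta}(z)$
  for small $\theta=\theta(K)$.
\end{proof}

\section{The Barenblatt solution}\label{sec:barenblatt}

We assume \eqref{eq:range} until the end of Section~\ref{sec:harnack}. The exponents
\eqref{eq:ab} satisfy
\begin{equation}\label{eq:ab-relations}
  a,b>0,\qquad a(p-2)+bp=1,\qquad a=d(1+2b),\qquad\mass(\lambda^{-a},\lambda^b)=1 .
\end{equation}
Consequently the rescaling
\[
  f^\lambda(t,x,v):=\lambda^af(\lambda t,\lambda^{1+b}x,\lambda^bv),\qquad\lambda>0,
\]
preserves both \eqref{eq:model} and the mass. For $p=2$ we take $\cB_M=M\Gamma$, for which
Theorem~\ref{thm:barenblatt} and \eqref{eq:bounded-level} below are evident. In this
section we therefore let $p\ne2$.

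\subsection{Decay and propagation}

\begin{lemma}\label{lem:smoothing}
  Let $f_0\in X$ have mass at most $M$ and let $f(t)=P_tf_0$. Then
  $\norm{f(t)}_{\L^\infty}\le C_Mt^{-a}$. If $p>2$ and
  $\supp f_0\subset\{|x|,|v|\le R\}$, then
  \[
    \supp f(t)\subset\{|v|\le R+C_Mt^b,\ |x-tv|\le R+C_Mt^{1+b}\}.
  \]
\end{lemma}

\begin{proof}
  Fix $T>0$. The number $K=\sup_{0<t\le T}t^a\norm{f(t)}_{\L^\infty}$ is finite, and we may
  assume $K>0$. Choose a time at which this expression exceeds $K/2$. After passing to some
  $f^\lambda$, this time is $1$. Since $\norm{f(t)}_{\L^\infty}$ does not increase, we have
  $f\le2^aK$ for $t\ge\frac12$, and $f^*(z_0)>K/2$ at a point with $t_0\in(\frac34,1)$.

  Let $\kappa=K/2$ and define $r$ by $\kappa^{2-p}r^p=\frac14$. The function $g$ given by
  \eqref{eq:scaling} satisfies $0\le g\le2^{a+1}$ in $Q$ and $g^*(0)>1$. By
  Lemma~\ref{lem:dg}, $|\{g>\frac12\}\cap Q|\gtrsim1$. The mass of $g$ is at most
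  $M/\mass(\kappa,r)$, so
  \[
    M\gtrsim\mass(\kappa,r)\approx\kappa r^{2d}\approx K^{\sN/p}.
  \]
  This bounds $K$ independently of $T$.

  For the support, apply Lemma~\ref{lem:barrier}(i) on $[0,2^{-n}t]$ with
  $K=\norm{f_0}_{\L^\infty}$, and then on the intervals $[s,2s]$, $s=2^{-n}t,\dots,t/2$,
  with $K=C_Ms^{-a}$. On the first interval the fronts advance by an amount that vanishes as
  $n\to\infty$. On $[s,2s]$ they advance by at most $C_Ms^b$ in $v$ and $C_Ms^{1+b}$ in
  $x-tv$, by \eqref{eq:ab-relations}. Since $b>0$, summation gives the claim.
\end{proof}

\subsection{Construction of the profile}

\begin{proposition}\label{prop:profile}
  There is a nonzero $F\in X$ such that $t^{-a}F(t^{-1-b}x,t^{-b}v)$ is a finite-mass
  solution and $F(Ox,Ov)=F(x,v)$ for all orthogonal matrices $O$. It has compact support if
  $p>2$, and $F\lesssim(1+|x|+|v|)^{-\gamma}$ if $p<2$.
\end{proposition}

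\begin{proof}
  For $g\in X$ and $\lambda\ge1$ put
  \[
    \cR_\lambda g(x,v)=\lambda^a(P_{\lambda-1}g)(\lambda^{1+b}x,\lambda^bv).
  \]
  If $f$ is the energy solution with $f(1)=g$, then $\cR_\lambda g=f^\lambda(1)$. Hence
  $\cR_\lambda\cR_\mu=\cR_{\lambda\mu}$. Each $\cR_\lambda$ preserves order and mass, is an
  $\L^1$ contraction, and commutes with the maps $(x,v)\mapsto(Ox,Ov)$.

  \textbf{Step 1. An integrable majorant.}
  Let $g=\one_{B_1\times B_1}$. By Lemma~\ref{lem:smoothing},
  $\cR_\lambda g\le\lambda^a\min\{1,C(\lambda-1)^{-a}\}\lesssim1$. For $p>2$ the same lemma
  confines all $\cR_\lambda g$ to one ball. For $p<2$, Lemma~\ref{lem:barrier}(ii) and the
  identity $a+(1-bp)/(2-p)=0$ give
  \[
    \cR_\lambda g(x,v)\lesssim|w|^{-\gamma}\quad\text{if }|w|\ge2,
    \qquad\text{for }w=v\text{ and for }w=x-(1-\lambda^{-1})v .
  \]
  Thus $\cR_\lambda g\lesssim(1+|x|+|v|)^{-\gamma}$ uniformly in $\lambda$. This majorant is
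  integrable because $\gamma>2d$.

  \textbf{Step 2. The upper limit is stationary.}
  Let $G_\mu$ be the least upper bound of $\{\cR_\lambda g:\lambda\ge\mu\}$ in the lattice
  $\L^1$. As $\mu\to\infty$, the functions $G_\mu$ decrease, and converge in $\L^1$, to some
  $F\in X$. This function has the stated symmetry and bounds, and $\int F\ge\int g>0$. For
  $\sigma\ge1$ and all $\lambda\ge\mu$ we have $\cR_\sigma G_\mu\ge\cR_{\sigma\lambda}g$.
  Therefore
  \[
    \cR_\sigma G_\mu\ge G_{\sigma\mu}\ge F .
  \]
  Letting $\mu\to\infty$ gives $\cR_\sigma F\ge F$. Both sides have the same mass, so
  $\cR_\sigma F=F$. This says that $t^{-a}F(t^{-1-b}x,t^{-b}v)$ is an energy solution on
  $[1,\infty)$. By scale invariance it is one on $[s,\infty)$ for every $s>0$.
\end{proof}

The scaling \eqref{eq:scaling} with $\kappa^{2-p}r^p=1$ preserves self-similarity and changes
the mass. We use it to normalise $F$ to a profile $F_1$ of mass one, and then to define
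$\cB_M$ through
\begin{equation}\label{eq:FM}
  F_M(x,v)=M^{p/\sN}F_1\bigl(M^{(2-p)/\sN}x,\ M^{(2-p)/\sN}v\bigr).
\end{equation}
For $p<2$, the decay of $F_M$ shows that $\cB_M$ is bounded by a multiple of
$\min\{t|v|^{-p},t^{p+1}|x|^{-p}\}^{1/(2-p)}$. Hence in all cases, up to null sets,
\begin{equation}\label{eq:bounded-level}
  \{\cB_M>k\}\cap\{0<t\le T\}\ \text{ is bounded for all }k,T>0 .
\end{equation}

\section{Expansion of positivity}\label{sec:expansion}

Let $\cP_M=\{z:t>0,\ (\cB_M)_*(z)>0\}$. This set is open. It is nonempty, by
Lemma~\ref{lem:cluster} applied after scaling at a point where $(\cB_M)^*>0$. So far we know
nothing about its location.

\subsection{Comparison with the Barenblatt solution}

\begin{lemma}\label{lem:spread}
  Let $M>0$ and let $\cK\subset\cP_M$ be compact. There are $\beta,s_0>0$, $H,L\ge2$, a
  neighbourhood $U'\subset LQ$ of $\cK$, and for each $s\in(0,s_0]$ a number
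  $\delta(s)\in(0,\frac12]$, such that the following holds. If $f\ge0$ is a
  $\delta(s)$-solution in $LQ\cap\{t>0\}$ and
  \[
    f\ge Hs^{-a}\quad\text{a.e.\ in }Q_{Hs^{-a},Hs^b}(0)\cap\{t>0\},
  \]
  then $f\ge\beta$ a.e.\ in $U'$.
\end{lemma}

It is essential that only $\delta$ depends on the scale $s$ of the initial bump.

\begin{proof}
  Write $\cB=\cB_M$ and $F=F_M$.

  \textbf{Step 1. Choice of constants.}
  Choose open sets $\cK\subset U'\Subset U\Subset\cP_M$ and $\beta,s_0,T>0$ such that
  $\cB\ge4\beta$ a.e.\ in $U$ and $U\subset\{s_0<t<T\}$. Let $\nu$ be given by
  Lemma~\ref{lem:dg} for $U'\Subset U$, the upper bound $2\beta$ and the level $\beta$.
  Fix $k>0$ so small that
  \[
    \frac{2T}\beta\int\min\{F,k\}\le\frac\nu2 .
  \]
  Take $H\ge\max\{2,\norm F_{\L^\infty}\}$ with $\{F>k\}\subset B_H\times B_H$. Using
  \eqref{eq:bounded-level}, take $L\ge 2+2T$ such that $\frac L2Q$ contains $U$ and
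  $\{\cB>\beta\}\cap\{0<t\le T\}$. By \eqref{eq:ab-relations},
  \begin{equation}\label{eq:initial-box}
    Q_{Hs^{-a},Hs^b}(0)=\{|t|<H^2s,\ |x|<H^3s^{1+b},\ |v|<Hs^b\}.
  \end{equation}
  We decrease $s_0$ so that this set lies in $LQ$ for $s\le s_0$.

  \textbf{Step 2. Removing the tail.}
  Let $W$ be the energy solution on $[s,\infty)$ with $W(s)=(\cB(s)-ks^{-a})_+$. By
  Lemma~\ref{lem:cauchy},
  \begin{equation}\label{eq:W}
    0\le W\le\cB,\qquad\norm{\cB(t)-W(t)}_{\L^1}\le\int\min\{F,k\},\qquad
    \norm{\nabla_vW}_{\L^p}^p\le HMs^{-a}.
  \end{equation}
  Put $u=W-\beta-f$ for $s<t<T$. Then $u_+$ vanishes outside $\frac L2Q$. By
  \eqref{eq:initial-box} and the hypothesis, $W(s)\le f(t)$ for a.e.\ $t\in(s,2s)$. For these
  times $u_+(t)\le|W(t)-W(s)|$, which tends to zero in $\L^2$ as $t\downarrow s$.

  \textbf{Step 3. Comparison up to an error.}
  If $|S-A_p(\zeta)|\le\delta|\zeta|^{p-1}$ with $\delta\le\frac12$, then
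  \begin{equation}\label{eq:almost-monotone}
    (A_p(\xi)-S)\cdot(\xi-\zeta)\ge-C\delta|\xi|^p\qquad\text{for all }\xi\in\R^d .
  \end{equation}
  Indeed, for $|\zeta|\ge R|\xi|$ the left-hand side is at least
  $(\frac12-R^{1-p}-2R^{-1})|\zeta|^p$, which is nonnegative for large $R=R(p)$. For
  $|\zeta|<R|\xi|$ it is at least $-\delta|\zeta|^{p-1}|\xi-\zeta|$ by the monotonicity of
  $A_p$. Now Lemma~\ref{lem:chain}(i) for $u_+^2$, together with \eqref{eq:almost-monotone}
  and Step~2, gives
  \begin{equation}\label{eq:u-small}
    \int u_+^2(t)\dx(x,v)\le C\delta HMs^{-a}\qquad\text{for a.e.\ }t\in(s,T).
  \end{equation}

  \textbf{Step 4. The pointwise bound.}
  At a.e.\ point of $U$ where $f<2\beta$, we have $\cB-W>\beta/2$ or $u>\beta/2$. By
  \eqref{eq:W} and \eqref{eq:u-small},
  \[
    |\{f<2\beta\}\cap U|\le\frac\nu2+\frac{4T}{\beta^2}\,C\delta HMs^{-a}\le\nu
  \]
  if $\delta=\delta(s)$ is a small multiple of $s^a$. Lemma~\ref{lem:dg} for $g=2\beta-f$
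  gives $f\ge\beta$ a.e.\ in $U'$.
\end{proof}

\subsection{Positivity at the origin}

\begin{proposition}\label{prop:centre}
  We have $(1,0,0)\in\cP_M$ for every $M>0$, and $\cP_M=\{t>0\}$ if $p\le2$. Every compact
  subset of $\{t>0\}$ is contained in $\cP_M$ for some $M$.
\end{proposition}

\begin{proof}
  We may assume $p\ne2$. Let $\cB=\cB_1$ and $\cP=\cP_1$.

  \textbf{Step 1. Admissible moves.}
  Let $\cK\subset\cP$ be compact and $z_0\in\cP$. We claim that there are $\varepsilon>0$ and
  a neighbourhood $V$ of $z_0$ such that
  \begin{equation}\label{eq:move}
    z\circ D_{\kappa,r}\cK\subset\cP\qquad\text{whenever }z\in V,\quad\kappa\le\varepsilon,
    \quad\mass(\kappa,r)\le\varepsilon .
  \end{equation}
  Let $H,s_0$ be given by Lemma~\ref{lem:spread}, and let $\cB\ge c_0>0$ a.e.\ in a
  neighbourhood $V'$ of $z_0$. Define $s$ by $\kappa Hs^{-a}=c_0$ and put $r'=rHs^b$. By
  \eqref{eq:ab-relations}, $\mass(c_0,r')=\mass(H,H)\mass(\kappa,r)$. So both $s$ and $r'$
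  are as small as we wish if $\varepsilon$ is small. In particular, $s\le s_0$ and
  $Q_{c_0,r'}(z)\subset V'$ for all $z$ in a smaller neighbourhood $V$ of $z_0$.
  Lemma~\ref{lem:spread} applies to the $0$-solution
  $\kappa^{-1}\cB(z\circ D_{\kappa,r}\,\cdot)$ and proves \eqref{eq:move}.

  As $\cP$ is open, nonempty and self-similar, it contains a point $(1,\xi,\omega)$ with
  $\xi\ne\omega$. By symmetry it contains the compact set $\cK$ of all $(1,O\xi,O\omega)$
  with $O$ orthogonal. Since $p\ne2$, we may prescribe $r$ and $\tau=\kappa^{2-p}r^p$ freely.
  Thus \eqref{eq:move} allows the move
  \[
    (t,x,v)\longmapsto(t+\tau,\ x+\tau v+\tau rO\xi,\ v+rO\omega)
  \]
  from any point near $z_0$, provided that
  \begin{equation}\label{eq:small-move}
    \kappa=(r^p/\tau)^{\frac1{p-2}}\qquad\text{and}\qquad\mass=\kappa\tau^dr^{2d}
  \end{equation}
  are small. We now reach a point $(t,0,0)$ in two moves.

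  \textbf{Step 2. The case $p>2$.}
  Start from $(1,\xi,\omega)$ and take $O=-\mathrm{Id}$, $r=1$ and $\tau$ large. This is
  admissible because $\kappa\to0$ and $\mass=\tau^{d-1/(p-2)}\to0$, by $p<2+\frac1d$. We
  reach a point $z_1=(t_1,x_1,0)\in\cP$. If $x_1\ne0$, choose $O$ and $\ell>0$ with
  $\ell O(\xi-\omega)=-x_1$, and let $r=\ell/\tau$ with a new parameter $\tau\to\infty$. Both
  quantities in \eqref{eq:small-move} tend to zero, and $(t_1,x_1,-rO\omega)\to z_1$. The
  move from this point ends at $(t_1+\tau,0,0)$.

  \textbf{Step 3. The case $p<2$.}
  Take $O=-\mathrm{Id}$, $r=1/\tau$ and $\tau<1$ small. Then $\kappa=\tau^{(p+1)/(2-p)}$ and
  $\mass=\kappa\tau^{-d}$ are small, because $\gamma>2d$. The move from
  $(1,\xi-\tau\omega,\omega)$, which is close to $(1,\xi,\omega)$, ends at
  $z_1=(t_1,0,-r_1\omega)\in\cP$, where $r_1=r-1>0$. Next take $O=\mathrm{Id}$, $r=r_1$ and a
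  new parameter $\tau\to0$. Both quantities in \eqref{eq:small-move} tend to zero, and
  $(t_1,\tau r_1(\omega-\xi),-r_1\omega)\to z_1$. The move from this point ends at
  $(t_1+\tau,0,0)$.

  \textbf{Step 4. Conclusion.}
  By self-similarity, $F_1$ has a positive essential infimum near the origin. By
  \eqref{eq:FM}, the same holds for $F_M$ on a ball whose radius is proportional to
  $M^{(p-2)/\sN}$. This radius can be made arbitrarily large, which proves the first and the
  last assertion. If $p<2$, apply \eqref{eq:move} with $z=(1,0,0)$ and
  $\cK=\{1\}\times\bar B_\rho\times\bar B_\rho$ for a small $\rho$, with $\tau=1$ and
  $r\to\infty$. Then $\kappa=r^{-\gamma}$ and $\mass=r^{2d-\gamma}$ tend to zero. Hence
  $\{2\}\times\R^{2d}\subset\cP$, and $\cP_M=\{t>0\}$ by scaling.
\end{proof}

\subsection{Growth of bumps}

The number $\delta(s)$ in Lemma~\ref{lem:spread} degenerates as $s\to0$. To treat all scales
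with one $\delta$, we will iterate the following step.

\begin{lemma}\label{lem:step}
  There are $\sigma,\delta_1\in(0,\frac12]$ and $\varrho,L_1\ge2$ with
  $\sigma^{2-p}\varrho^p\ge2$ such that the following holds. If $f\ge0$ is a
  $\delta_1$-solution in $z\circ D_{\kappa,r}(L_1Q)$ with a $(\kappa,r)$-bump at $z$, then
  $f$ has a $(\sigma\kappa,\varrho r)$-bump at a point of $z\circ D_{\kappa,r}(L_1Q)$.
\end{lemma}

\begin{proof}
  By Proposition~\ref{prop:centre}, Lemma~\ref{lem:spread} applies to $M=1$ and
  $\cK=\{(1,0,0)\}$. Choose $\rho>0$ with $Q_{\beta,\rho}((1,0,0))\subset U'$. Then an
  $(Hs^{-a},Hs^b)$-bump at the origin produces a $(\beta,\rho)$-bump at $(1,0,0)$. Put
  \[
    \sigma=\beta H^{-1}s^a,\qquad\varrho=\rho H^{-1}s^{-b},\qquad\text{so that}\qquad
    \sigma^{2-p}\varrho^p=\beta^{2-p}\rho^pH^{-2}s^{-1}.
  \]
  Since $a,b>0$, we can fix $s$ so small that the required inequalities hold. Let
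  $\delta_1=\delta(s)$, choose $L_1$ with $LQ\subset D_{Hs^{-a},Hs^b}(L_1Q)$, and apply
  \eqref{eq:scaling}.
\end{proof}

\section{The Harnack inequality}\label{sec:harnack}

We first prove a normalised statement, which does not presuppose continuity.

\begin{proposition}\label{prop:harnack}
  Let $\cK^-,\cK^+\subset\R^{1+2d}$ be compact with $\max_{\cK^-}t<\min_{\cK^+}t$. There are
  $\delta\in(0,\frac12]$ and $C_0,L\ge2$, with $\cK^\pm\subset LQ$, such that every
  $\delta$-solution $f\ge0$ in $LQ$ satisfies
  \[
    \max_{\cK^-}f^*>C_0\quad\Longrightarrow\quad\min_{\cK^+}f_*\ge C_0^{-1}.
  \]
\end{proposition}

\begin{proof}
  Let $\sigma,\varrho,L_1,\delta_1$ be as in Lemma~\ref{lem:step}, and let $\theta$ be given
  by Lemma~\ref{lem:cluster} for $K=1/\sigma$.

  \textbf{Step 1. Reduction to one bump.}
  Let $V$ be the Euclidean $\varepsilon$-neighbourhood of $\cK^-$, with $\varepsilon$ so small
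  that the compact set $\cK=\{z^{-1}\circ z':z\in\bar V,\ z'\in\cK^+\}$ lies in $\{t>0\}$.
  By Proposition~\ref{prop:centre}, Lemma~\ref{lem:spread} applies to $\cK$ for a suitable
  $M$. Denote its constants by $\beta,s_0,H,L_2,\delta_2(s)$, and choose $L$ with
  $\bar V\circ(L_2Q)\Subset LQ$. For $s\le s_0$, to be fixed in Step~2, put
  \[
    \kappa_0=Hs^{-a},\quad r_0=Hs^b,\quad\delta=\min\{\delta_1,\delta_2(s)\},\quad
    C_0=\max\{2,4\kappa_0,\beta^{-1}\}.
  \]
  If $f$ has a $(\kappa_0,r_0)$-bump at some $z\in V$, then Lemma~\ref{lem:spread} for
  $f(z\circ\cdot)$ gives $f_*\ge\beta$ on $\cK^+$. It remains to find such a bump.

  \textbf{Step 2. A sequence of scales.}
  For $j\ge0$ let $\kappa_j=\sigma^{-j}\kappa_0$ and $r_j=\varrho^{-j}r_0$. Then
  \[
    r_j\le2^{-j}Hs^b,\qquad\kappa_j^{2-p}r_j^p\le2^{-j}H^2s .
  \]
  The numbers $H,L_1,\theta$ and the set $V$ do not depend on $s$. We can therefore fix $s$
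  so small that, for all $j\ge0$ and $z\in V$,
  \begin{equation}\label{eq:displacement}
    \bigl(z\circ D_{\kappa_j,r_j}(L_1Q)\bigr)\cup Q_{4\kappa_j,r_j/\theta}(z)
    \subset\{z':|z'-z|<2^{-j-3}\varepsilon\}.
  \end{equation}
  Below we start in $\cK^-$ and move within these sets, using each index $j$ at most twice.
  The total displacement is at most $\varepsilon/2$, so all points and sets that occur lie
  in $V$.

  \textbf{Step 3. Selection of a point.}
  Choose $z_0\in\cK^-$ with $f^*(z_0)>4\kappa_0$. Suppose that $f^*(z_j)>4\kappa_j$. If
  $Q_{4\kappa_j,r_j/\theta}(z_j)$ contains a point at which $f^*>4\kappa_{j+1}$, call it
  $z_{j+1}$ and continue. Since $f$ is bounded on $V$ and $\kappa_j\to\infty$, the process
  stops at some index $J$. Then
  \[
    f^*(z_J)>4\kappa_J,\qquad
    f\le4\kappa_J/\sigma\quad\text{a.e.\ in }Q_{4\kappa_J,r_J/\theta}(z_J).
  \]
  By Lemma~\ref{lem:cluster} and \eqref{eq:scaling}, $f$ has a $(\kappa_J,r_J)$-bump at a
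  point of this cylinder.

  \textbf{Step 4. Return to the first scale.}
  By Lemma~\ref{lem:step}, a $(\kappa_j,r_j)$-bump at $z$ yields a
  $(\kappa_{j-1},r_{j-1})$-bump at a point of $z\circ D_{\kappa_j,r_j}(L_1Q)$. After $J$
  applications we have a $(\kappa_0,r_0)$-bump, and its centre lies in $V$ by
  \eqref{eq:displacement}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
  Fix $\delta,C_0,L$ such that Proposition~\ref{prop:harnack} holds for each of the three
  pairs $(\cK^-,\cK^+)$ given by
  \[
    \bigl(\{(-1,0,0)\},\tfrac12\bar Q\bigr),\qquad
    \bigl(\{0\},\overline{Q^+}\bigr),\qquad\bigl(\overline{Q^-},\{0\}\bigr).
  \]

  \textbf{Step 1. H\"older continuity.}
  Let $f$ be a $\delta$-solution in $Q$ with $0\le f\le1$. Put $\kappa=1/(4C_0)$ and choose
  $r$ with $D_{\kappa,r}(LQ)\subset Q$. At the point $D_{\kappa,r}(-1,0,0)$, one of $f^*$ and
  $(1-f)^*$ is at least $\frac12>C_0\kappa$. Applying the proposition with the first pair to
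  the corresponding rescaled function, we see that the essential oscillation of $f$ on
  $D_{\kappa,r}(\frac12Q)$ is at most $\mu:=1-\kappa/C_0$. Choose $\rho$ with
  $D_{\mu,\rho}Q\subset D_{\kappa,r}(\frac12Q)$. Up to an additive constant,
  $\mu^{-1}f(D_{\mu,\rho}\,\cdot)$ satisfies the same hypotheses as $f$. By induction, the
  essential oscillation of $f$ on $D_{\mu,\rho}^nQ$ is at most $\mu^n$, and this set contains
  $c_1^nQ$ for some $c_1\in(0,1)$.

  By \eqref{eq:scaling}, this applies around every point of the domain. So every
  $\delta$-solution has a locally H\"older continuous representative. The exponent depends only
  on $d$ and $p$, and the norm on $\Omega'\Subset\Omega$ is bounded in terms of $\Omega'$,
  $\Omega$ and $\norm f_{\L^\infty(\Omega)}$.

  \textbf{Step 2. The pointwise inequalities.}
  Let $c=1/(2C_0)$ and $C=2C_0^2$, and let $g$ be the function \eqref{eq:scaling}. If
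  $\kappa=cf(z_0)$, then $g(0)=2C_0$. The second pair gives $g\ge1/C_0$ on $Q^+$, which is
  \eqref{eq:forward}. If $\kappa=c^{-1}f(z_0)$, then $g(0)<1/C_0$. The third pair gives
  $g\le C_0$ on $Q^-$, which is \eqref{eq:backward}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barenblatt}]
  The solution $\cB_M$ and its upper bounds were obtained in Section~\ref{sec:barenblatt}. It
  is continuous by Theorem~\ref{thm:harnack}, and Proposition~\ref{prop:centre} gives the
  positivity statements.
\end{proof}

\section{Sharpness of the range}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
  Suppose that \eqref{eq:forward} holds with some $c,C,L$. We may assume $L\ge2$, and implicit
  constants may depend on $c,C,L$.

  \textbf{Step 0. The solutions used.}
  Let $f(t)=P_tf_0$, where $f_0\neq0$ is Lipschitz and compactly supported with
  $0\le f_0\le1$. By Galilean invariance and $\L^\infty$ contraction, $f(t,y+tv,v)$ is
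  Lipschitz in $(y,v)$, uniformly in $t$. Together with continuity in $\L^2$, this shows that
  $f$ is continuous on $[0,\infty)\times\R^{2d}$. Also $0\le f\le1$ and
  $\int f(t)\le\int f_0$. With $\tau=\kappa^{2-p}r^p$, the slice of $Q^+_{\kappa,r}(z_0)$ at
  time $t_0+\frac32\tau$ has measure $|B_1|^2\tau^dr^{2d}$.

  \textbf{Step 1. The case $p\le2-\frac2{2d+1}$.}
  Choose $t_0>0$ with $f(t_0)\ne0$, and put $\tau=t_0/L$ and $t_1=t_0+\frac32\tau$. Being
  continuous and integrable, $f(t_0)$ takes every small positive value $\lambda$. At a point
  with this value we apply \eqref{eq:forward} in $\Omega=\{t>0\}$, with $\kappa=c\lambda$ and
  $r=(\tau\kappa^{p-2})^{1/p}$. This gives
  \[
    |\{f(t_1)\ge\lambda/C\}|\gtrsim\tau^{d+2d/p}\lambda^{-2d/\gamma}
    \qquad\text{for all small }\lambda>0 .
  \]
  In the present range $\gamma\le2d$. Integration in $\lambda$ yields $\int f(t_1)=\infty$, a
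  contradiction.

  \textbf{Step 2. The case $p\ge2+\frac1d$: leaving the initial velocities.}
  Choose $f_0$ with $\one_{B_n\times B_{1/2}}\le f_0\le\one_{B_{2n}\times B_1}$. We claim that,
  for large $n$, $f$ is positive somewhere in $\{|v|>1\}$. Suppose not, and put
  $t_0=L(6^{-d}c)^{2-p}2^p$. By Lemma~\ref{lem:barrier}(i), $f(t_0)$ vanishes outside
  $B_{3n}\times B_1$ if $n$ is large. By Lemma~\ref{lem:mass}, $f(z_0)\ge6^{-d}$ at some point
  $z_0=(t_0,x_0,v_0)$. Then \eqref{eq:forward} applies in $\{t>0\}$ with $r=2$. It shows that
  every velocity in $B_2(v_0)$ occurs in the set $\{f>0\}$. This contradicts our supposition.

  \textbf{Step 3. The case $p\ge2+\frac1d$: conclusion.}
  Fix such an $n$ and extend $f$ by zero to $t<0$. As $f_0=0$ for $|v|\ge1$, the extension is a
  bounded continuous solution in $\Omega=\R\times\R^d\times\{|v|>1\}$. At any $z_0\in\Omega$ with
  $f(z_0)>0$, we may thus use \eqref{eq:forward} with $r=(|v_0|-1)/L$, however small $f(z_0)$ is.

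  This has two consequences. First, $f$ is positive at a point whose velocity satisfies
  $|v|-1=(1+\frac1{2L})(|v_0|-1)$. By Step~2 and iteration, there are such points $z_0$ with
  $|v_0|$, and hence $r$, arbitrarily large. Second, since $\kappa\le c$ and $1-d(p-2)\le0$,
  \[
    \int f_0\gtrsim\kappa\tau^dr^{2d}=\kappa^{1-d(p-2)}r^{d(p+2)}\gtrsim r^{d(p+2)} .
  \]
  These two statements are incompatible.
\end{proof}

\section{Uniqueness and large-time behaviour}\label{sec:unique}

Let $2<p<2+\frac1d$. Finite-mass solutions are continuous by Theorem~\ref{thm:harnack}. The
following lemma, proved with Moser's logarithmic test function, takes the place of a strong
comparison principle.

\begin{lemma}\label{lem:characteristic}
  Let $f,g$ be finite-mass solutions whose supports are bounded on bounded time intervals.
  Suppose that $\int(f-g)_+\dx(x,v)$ is constant in time. If $f>g$ at the point
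  $(t_1,y+t_1v,v)$, then $f\ge g$ at $(t,y+tv,v)$ for all $t\ge t_1$.
\end{lemma}

\begin{proof}
  Let $w=(f-g)_+$ and $J=\one_{\{w>0\}}(A_p(\nabla_vf)-A_p(\nabla_vg))$. By
  Lemma~\ref{lem:chain}(i), $\nabla_v\cdot J-Yw$ is a nonnegative measure. It annihilates test
  functions of $t$ alone, because the mass of $w$ is constant. Hence $Yw=\nabla_v\cdot J$.

  Put $\mathfrak a=(|\nabla_vf|+|\nabla_vg|)^{p-2}$, which is locally integrable since $p>2$.
  The standard inequalities $|J|\lesssim\mathfrak a|\nabla_vw|$ and
  $J\cdot\nabla_vw\gtrsim\mathfrak a|\nabla_vw|^2$ give
  $|J|^2\lesssim\mathfrak a\,J\cdot\nabla_vw$. For $\varphi\in\Cont_c^\infty(\{t>0\})$ and
  $\varepsilon>0$, the chain rule and Young's inequality yield
  \begin{align*}
    -\int\log\Bigl(1+\frac w\varepsilon\Bigr)Y\varphi^2
     & =\int\varphi^2\frac{J\cdot\nabla_vw}{(w+\varepsilon)^2}
    -2\int\varphi\frac{J\cdot\nabla_v\varphi}{w+\varepsilon}  \\
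     & \ge-C\int\mathfrak a|\nabla_v\varphi|^2 .
  \end{align*}
  Divide by $\log(1/\varepsilon)$ and let $\varepsilon\to0$. By dominated convergence,
  $-\int\one_{\{w>0\}}Y\varphi^2\ge0$. We use this in the coordinates $(t,y,v)$, where
  $Y=\partial_t$, with mollifiers of the form $\varphi^2$. It follows that
  $\partial_t\one_{\{w>0\}}\ge0$. Since $w>0$ near $(t_1,y,v)$, we have $w>0$ at almost every
  $(t,y',v')$ with $t>t_1$ and $(y',v')$ near $(y,v)$. The claim follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotics}]
  We use the rescaling method of \cite{KV}. Consider the support condition
  \begin{equation}\label{eq:support}
    \supp f(t)\subset\{|x|\le Rt^{1+b},\ |v|\le Rt^b\}
  \end{equation}
  with a constant $R$. In Steps 1 and 2, $f$ is a solution of mass $M$, and we are in one of
  two situations. Either $f$ is an energy solution on $[1,\infty)$ with $f(1)\in X$,
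  \eqref{eq:support} holds for $t\ge1$, and $\lambda_n\to\infty$; or $f$ is a finite-mass
  solution, \eqref{eq:support} holds for $t>0$, and $\lambda_n\to0$.

  \textbf{Step 1. Limits of rescalings.}
  On compact time intervals in $(0,\infty)$ and for large $n$, the functions $f^{\lambda_n}$
  satisfy \eqref{eq:support}. They are uniformly bounded by Lemma~\ref{lem:smoothing}, and
  equicontinuous by the H\"older estimate. A subsequence converges locally uniformly, and in
  $\L^1$ at each time, to some $G$. By contraction, $G(t)=P_{t-s}G(s)$ for $0<s<t$. So $G$ is a
  finite-mass solution of mass $M$ that satisfies \eqref{eq:support} and $G\le C_Mt^{-a}$.

  For each $m>0$, the function $t\mapsto\int(f-\cB_m)_+(t)$ is bounded and monotone. Since
  $\cB_m$ is invariant under the rescaling,
  \[
    \int(G-\cB_m)_+(t)=\lim_{n\to\infty}\int(f-\cB_m)_+(\lambda_nt)
  \]
  does not depend on $t$. Neither does $\int(\cB_m-G)_+(t)$, which differs from it by $m-M$.

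  \textbf{Step 2. Identification of the limit.}
  Suppose that $G(1)\ne F_M$. The masses agree, so $G(1)-F_M$ takes both signs. By
  \eqref{eq:FM} and continuity, there are $m_1<M<m_2$ such that $G(1)<F_{m_1}$ at one point
  and $G(1)>F_{m_2}$ at another. By Lemma~\ref{lem:characteristic}, $G\ge\cB_{m_2}$ along a
  line $(t,y+tv,v)$, $t\ge1$. In other words,
  \[
    G^\lambda(1,\zeta_\lambda)\ge F_{m_2}(\zeta_\lambda)\quad\text{for }\lambda\ge1,\qquad
    \zeta_\lambda=\bigl(\lambda^{-1-b}y+\lambda^{-b}v,\ \lambda^{-b}v\bigr).
  \]
  As $b>0$, we have $\zeta_\lambda\to0$ for $\lambda\to\infty$. The functions $G^\lambda$ are
  bounded by $C_Mt^{-a}$, and hence equicontinuous near $(1,0,0)$. Arguing in the same way
  for $m_1$, we obtain
  \[
    F_{m_2}(0,0)\le\liminf_{\lambda\to\infty}G^\lambda(1,0,0)
    \le\limsup_{\lambda\to\infty}G^\lambda(1,0,0)\le F_{m_1}(0,0).
  \]
  This is impossible, since $F_m(0,0)=m^{p/\sN}F_1(0,0)$ and $F_1(0,0)>0$. Thus $G(1)=F_M$ for
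  every subsequential limit, and
  \begin{equation}\label{eq:convergence}
    \norm{f(\lambda_n)-\cB_M(\lambda_n)}_{\L^1}=\norm{f^{\lambda_n}(1)-F_M}_{\L^1}\to0 .
  \end{equation}

  \textbf{Step 3. Large times.}
  Now let $f$ be any finite-mass solution of mass $M$. Let $g$ be the energy solution whose
  datum at time $1$ is $f(1)$ restricted to a large ball, and let $M'$ be its mass. By
  Lemma~\ref{lem:smoothing}, $g$ satisfies \eqref{eq:support} for $t\ge1$. Contraction and
  \eqref{eq:convergence} for $g$ give
  \[
    \limsup_{t\to\infty}\norm{f(t)-\cB_M(t)}_{\L^1}\le M-M'+\norm{F_{M'}-F_M}_{\L^1}.
  \]
  The right-hand side tends to zero as the ball grows, so $f^\lambda(1)\to F_M$ in $\L^1$.
  The functions $f^\lambda$ are uniformly bounded on $\{t>\frac12\}$. By the H\"older estimate
  and Galilean invariance, the $f^\lambda(1)$ are uniformly equicontinuous on all of $\R^{2d}$.
  The convergence is therefore uniform as well. This proves the first assertion.

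  \textbf{Step 4. Uniqueness.}
  Suppose that $f(s)$ converges narrowly to $M$ times the Dirac mass. For $\rho,s>0$, let $g$
  be the energy solution with $g(s)=f(s)\one_{B_\rho\times B_\rho}$. For fixed $\rho$ and $t$,
  contraction gives $\norm{f(t)-g(t)}_{\L^1}\to0$ as $s\to0$. By Lemma~\ref{lem:smoothing},
  \[
    \supp g(t)\subset\{|v|\le\rho+C_Mt^b,\ |x|\le\rho(1+t)+2C_Mt^{1+b}\}.
  \]
  Letting $s\to0$ and then $\rho\to0$, we see that $f$ satisfies \eqref{eq:support} for all
  $t>0$. So \eqref{eq:convergence} holds with $\lambda_n\to0$. As
  $\norm{f(t)-\cB_M(t)}_{\L^1}$ does not increase, it vanishes identically.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDM}
E.~Bouin, J.~Dolbeault, and A.~Mellet.
Nonlinear kinetic Fokker--Planck equations: existence and diffusion limits.
arXiv:2606.31899, 2026.

\bibitem{BCD}
G.~Brigati, G.~Carlier, and J.~Dolbeault.
The fundamental solution of a nonlinear kinetic Fokker--Planck equation.
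arXiv:2603.26650, 2026.

\bibitem{CMV}
S.~Ciani, S.~Mosconi, and V.~Vespri.
Parabolic Harnack estimates for anisotropic slow diffusion.
\emph{J. Anal. Math.}, 149:611--642, 2023. arXiv:2012.09685.

\bibitem{DB}
E.~DiBenedetto.
Intrinsic Harnack type inequalities for solutions of certain degenerate parabolic equations.
\emph{Arch. Rational Mech. Anal.}, 100:129--147, 1988.

\bibitem{DGVc}
E.~DiBenedetto, U.~Gianazza, and V.~Vespri.
Local clustering of the non-zero set of functions in $W^{1,1}(E)$.
\emph{Rend. Lincei Mat. Appl.}, 17:223--225, 2006.

\bibitem{DGV}
E.~DiBenedetto, U.~Gianazza, and V.~Vespri.
\emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}.
Springer, New York, 2012.

\bibitem{DK}
E.~DiBenedetto and Y.~C. Kwong.
Harnack estimates and extinction profile for weak solutions of certain singular parabolic equations.
\emph{Trans. Amer. Math. Soc.}, 330:783--811, 1992.

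\bibitem{DNZ}
H.~Dietert, L.~Niebel, and R.~Zacher.
Nonlinear kinetic diffusion equations with $p$-growth.
arXiv:2605.18521, 2026.

\bibitem{GN}
P.~Garain and K.~Nystr\"om.
On regularity and existence of weak solutions to nonlinear Kolmogorov--Fokker--Planck type
equations with rough coefficients.
\emph{Math. Eng.}, 5(2), 2023. arXiv:2204.12277.

\bibitem{GIMV}
F.~Golse, C.~Imbert, C.~Mouhot, and A.~F. Vasseur.
Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application
to the Landau equation.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 19:253--295, 2019.

\bibitem{HWZ}
Z.~Hao, Z.~Wu, and X.~Zhang.
Kinetic Fokker--Planck equations with nonlinear diffusion.
arXiv:2607.00458, 2026.

\bibitem{KV}
S.~Kamin and J.~L. V\'azquez.
Fundamental solutions and asymptotic behaviour for the $p$-Laplacian equation.
\emph{Rev. Mat. Iberoamericana}, 4:339--354, 1988.

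\bibitem{Lions}
J.-L. Lions.
\emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}.
Dunod, Paris, 1969.

\bibitem{N}
L.~Niebel.
On the kinetic $p$-Laplace equation with nonlocal diffusion.
arXiv:2605.21080, 2026.

\bibitem{PP}
A.~Pascucci and S.~Polidoro.
The Moser's iterative method for a class of ultraparabolic equations.
\emph{Commun. Contemp. Math.}, 6:395--417, 2004.

\end{thebibliography}

\end{document}
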